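\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand\Mg[1]{\overline{\mathcal{M}}_{#1}}
\def\QQ{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\Q{\mathcal{Q}}
\def\O{\mathcal{O}}
\def\fo{\mathfrak{o}}
\def\fm{\mathfrak{m}}
\def\id{\mathrm{id}}
\def\ra{\rightarrow}
\def\co{\colon\thinspace}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}

\begin{document}
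\title{Nef cones of projective varieties as sections of the nef cone of $\Mg{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nef cone of any projective variety over $\Qb$ is a rational linear section of the nef cone of $\Mg{g,n}$ for all but finitely many $(g,n)$, compatibly with reduction modulo almost every prime.
\end{abstract}
\maketitle

\section{Introduction}
\label{S:introduction}

In \cite{Fed}, Fedorchuk wrote down nef and ample divisors on Hassett's spaces $\Mg{g,\A}$ \cite{Has} and used them to identify these spaces with log canonical models of $\Mg{g,n}$. Behind results of this kind is Mumford's problem of describing all nef divisors on $\Mg{g,n}$. The expected answer was the F-conjecture \cite{GKM}: a divisor should be nef as soon as it is \emph{F-nef}, that is, non-negative on the one-dimensional strata (\emph{F-curves}). This holds on $\Mg{0,n}$ for $n\leq 8$ \cite{KM, FM}. Alexeev has recently shown that it fails for large $n$, both in characteristic zero \cite{Al1} and in positive characteristic \cite{Al2}. His theorems show that the F-inequalities are not enough, but do not say what should replace them.

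We show that Mumford's problem contains the problem of finding the nef cone of an arbitrary variety. Let $X$ be a projective variety over a number field, and let $L_1,\dots,L_r$ be numerically independent line bundles on $X$. For all but finitely many $(g,n)$, we construct $\QQ$-divisors $D_1,\dots,D_r$ on $\Mg{g,n}$ such that, for all real $a_1,\dots,a_r$,
\[
\sum a_iL_i \ \text{ is nef on } X \quad\Longleftrightarrow\quad \sum a_iD_i \ \text{ is nef on } \Mg{g,n}.
\]
The same divisors work modulo all but finitely many primes (Theorem \ref{T:main}). In particular, every nef cone over $\Qb$ is a linear section of the nef cone of $\Mg{g}$ for all large $g$. It follows that this cone is not semialgebraic, and that for a fixed large $g$ it takes infinitely many values as the characteristic varies (Corollaries \ref{C:cones} and \ref{C:primes}).

The statement is a form of Murphy's law in the sense of Mn\"ev \cite{Mn} and Vakil \cite{Va}. As in their work, equations are encoded by von Staudt's constructions. The new difficulty is that nefness is tested on all curves, including those in the boundary, where such constructions collapse. We overcome it with one nef divisor, which forces four points to be distinct and harmonic whenever a fifth point moves (Theorem \ref{T:gadget}). To obtain it, we glue copies of an arbitrary counterexample to the F-conjecture along the involutions of its four-point subsets, and apply the rigidity results of Section \ref{S:circles}. Genus $0$ is treated in Section \ref{S:genus-zero}, and positive genus in Section \ref{S:positive-genus}.

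From \cite{Al1} we use only the following statement, of which we give no new proof.

\begin{theorem}[{Alexeev \cite[Theorem 1.1, Corollary 1.2]{Al1}}]\label{T:alexeev}
For some $n$, there is an F-nef divisor on $\Mg{0,n}$ over $\Qb$ that is not nef.
\end{theorem}

We also borrow Alexeev's idea of marking all points of a projective line over a function field and arguing by compactness. Fibers of products of forgetful maps were studied by Castravet and Tevelev \cite{CT}. The passage to positive genus adapts to nef divisors a construction of Fedorchuk and Mellit \cite{FM} for F-nef divisors. It also uses the ample divisors of \cite{Fed} and the Bridge Theorem of \cite{GKM}.

Objects defined over $\QQ$ are tacitly spread out over some $\ZZ[1/N]$. A statement holds \emph{in almost all characteristics} if, for some $p_0$, it holds over every algebraically closed field of characteristic $0$ or $p>p_0$. A variety over a number field is regarded as an integral scheme over $\QQ$.

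\section{Configurations}
\label{S:configurations}

\subsection{Tautological divisors}
Let $S$ be a finite set of labels. If $f$ is a function on subsets of $S$ with $f(I)=f(S\setminus I)$ and $f(\emptyset)=0$, put
\[
D(f)=\sum_{i\in S} f(\{i\})\psi_i-\sum_{I} f(I)\Delta_I ,
\]
where the second sum is over the boundary divisors of $\Mg{0,S}$. Every divisor class has this form, and $\Pic(\Mg{0,S})$ does not depend on the base field \cite{Ke}.

A map $\iota\co S'\ra S$ gives a morphism $\Mg{0,S}\ra\Mg{0,S'}$ over $\ZZ$. It forgets the labels outside $\iota(S')$, and attaches at each remaining label a fixed trivalent tail marked by its fiber. We write $\iota_\sharp$ for the pullback of divisors, with $\iota_\sharp=0$ if $|\iota(S')|\leq 3$. By the standard pullback formulae,
\[
\iota_\sharp D(f)=D\bigl(I\mapsto f(\iota^{-1}I)\bigr).
\]
When $\iota$ is an inclusion, we omit $\iota_\sharp$.

Let $k$ be an algebraically closed field and $\Omega$ an algebraic closure of $k(t)$. An $\Omega$-point $\xi$ of a projective $k$-scheme comes from a smooth projective curve $B$ with $k(t)\subset k(B)\subset\Omega$. For a divisor $D$, put $D(\xi)=\deg_B(\xi^*D)/[k(B):k(t)]$. For $\O_{\PP^1}(1)$ this is the usual height $h$ on $\PP^1(\Omega)$. It satisfies $h(1/u)=h(u)$ and $h(u\pm v),\,h(uv)\leq h(u)+h(v)$. The height of a root of a monic polynomial is at most the sum of the heights of the coefficients. The height of a cross-ratio is at most the sum of the heights of the four points.

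A \emph{configuration} on $S$ is any map $x\co S\ra\PP^1(\Omega)$. Its image is a point of $\mathcal{M}_{0,x(S)}(\Omega)$, and attaching tails gives a point of $\Mg{0,S}(\Omega)$. We write $D(x)$ for the degree of $D$ at this point, with $D(x)=0$ if $|x(S)|\leq 3$. Then
\[
(\iota_\sharp D)(x)=D(x\circ\iota).
\]
Let $\xi\in\Mg{0,S}(\Omega)$. Projecting the marked points to a component $v$ of the corresponding stable curve gives a configuration $x_v$. The Picard group of a stratum is the sum of those of its factors, so
\begin{equation}\label{E:vertices}
D(\xi)=\sum_v D(x_v).
\end{equation}
Hence $D$ is nef if and only if $D(x)\geq 0$ for all configurations $x$.

A \emph{quadruple} is a four-element subset $T\subset S$. Let $P_T$ be the pullback of the point class of $\Mg{0,T}$. Then $P_T(x)$ is the height of the cross-ratio of $x(T)$ if $x|_T$ is injective, and is $0$ otherwise. We say that $x$ \emph{fixes} $T$ if $P_T(x)=0$, and \emph{moves} $T$ otherwise. By \eqref{E:vertices}, the product of all forgetful maps to $\Mg{0,4}$ is finite. So $H=H_S=\sum_T P_T$ is ample.

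\subsection{Three lemmas}
The first lemma extracts from a non-nef divisor a supply of configurations whose moving quadruples cannot move separately.

\begin{lemma}\label{L:seed}
Let $D$ be a $\QQ$-divisor on $\Mg{0,S}$ and $\Q_0$ a set of quadruples. Suppose that $D(x)<0$ for some $x$ fixing all members of $\Q_0$. Then there are a set of quadruples $\Q\supset\Q_0$ and real numbers $\tau>0$, $C\geq 1$ such that $E=D+\tau H$ has the following properties.
\begin{enumerate}
\item $E(x)\geq 0$ if $x$ fixes $\Q$.
\item $H(x)\leq C\bigl(E(x)+P_T(x)\bigr)$ if $x$ fixes $\Q$ and $T\notin\Q$.
\item For every $\epsilon>0$ there is a configuration $\iota$ that fixes exactly the quadruples in $\Q$ and satisfies $D(\iota)<0$ and $E(\iota)\leq\epsilon H(\iota)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\Q\supset \Q_0$ maximal among the sets fixed by some $x$ with $D(x)<0$. Let $\tau$ be the supremum of $-D(x)/H(x)$ over all $x$ that fix $\Q$ and have $H(x)>0$. It is finite because $H$ is ample. This gives (1) and (3).

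Let $T\notin\Q$. By maximality and \eqref{E:vertices}, $D$ is nef on the fibers of the product of the forgetful maps indexed by $\Q\cup\{T\}$. For a rational $\tau'\in(0,\tau)$, the divisor $D+\tau'H$ is therefore relatively ample. So $D+\tau'H+N(P_T+\sum_{T'\in\Q}P_{T'})$ is ample for $N\gg0$. If $x$ fixes $\Q$, we get $(\tau-\tau')H(x)\leq E(x)+NP_T(x)$, which proves (2).
\end{proof}

\begin{lemma}\label{L:twist}
Let $\pi\co W\ra Y$ be a morphism of projective schemes over $\QQ$, and let $Z\subset W$ be closed. Let $E$ and $A$ be $\QQ$-line bundles on $W$, with $A$ relatively ample, and let $B$ be ample on $Y$. Suppose that $E$ is non-negative on every contracted curve of $W_{\Qb}$ not contained in $Z$. Then there is an $N$ such that, in almost all characteristics, $E+A+N\pi^*B$ is non-negative on every curve not contained in $Z$.
\end{lemma}
\begin{proof}
By specialization, the hypothesis also holds over $\CC$. Let $V\subset W$ be an integral closed subscheme not contained in $Z$. Embed the function field of $\pi(V)$ in $\CC$, and let $V_0$ be the resulting geometric generic fiber of $V\ra\pi(V)$. No component of $V_0$ lies in $Z$. A divisor on a complex projective manifold is pseudoeffective if it is non-negative on all movable curves \cite[Theorem 0.2]{BDPP}. Applying this on resolutions, we see that $E+A$ is big on every component of $V_0$. So a positive multiple of $E+A$ has a non-zero section on $V_0$, and its direct image from $V$ is non-zero. For $N\gg0$, a positive multiple of $E+A+N\pi^*B$ then has a non-zero section on $V$.

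By Noetherian induction, $W\setminus Z$ is covered by finitely many sets $\{s_i\neq0\}\subset V_i$, where $s_i$ is such a section for $N=N_i$. This covering spreads out. A curve whose generic point lies in $\{s_i\neq 0\}$ has non-negative degree for every $N\geq N_i$.
\end{proof}

If $\pi$ contracts no curve outside $Z$, the hypothesis holds for every $E$. In that case a multiple of $\pi^*B$ dominates any given divisor on all curves not contained in $Z$.

\begin{definition}
Let $X$ be a projective variety over $\QQ$, and let $\Lambda\subset\Pic(X)_\QQ$ be a subspace containing no non-zero numerically trivial class. A linear map $\Phi\co\Lambda\ra\Pic(Y)_\QQ$ is \emph{faithful} if the following holds in almost all characteristics: a class $L\in\Lambda_\RR$ is nef if and only if $\Phi(L)$ is nef.
\end{definition}

\begin{lemma}\label{L:linear}
Fix a norm on $\Lambda_\RR$. Let $\Psi\co\Lambda\ra\Pic(Y)_\QQ$ be linear and let $Q\in\Pic(Y)_\QQ$. Suppose that, in almost all characteristics,
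\begin{enumerate}
\item if $L$ is nef, then $\Psi(L)+sQ$ is nef for all $s\geq\Vert L\Vert$;
\item if $\Psi(L)+sQ$ is nef for some $s\in\RR$, then $L$ is nef.
\end{enumerate}
Then $L\mapsto\Psi(L)+s(L)Q$ is faithful for some linear form $s$ on $\Lambda$.
\end{lemma}
\begin{proof}
Choose finitely many curves $B_i\subset X$ such that $L\mapsto(L\cdot B_i)_i$ is injective. For $N\gg0$, the form $s(L)=N\sum_i L\cdot B_i$ is at least $\Vert L\Vert$ whenever all $L\cdot B_i\geq0$.
\end{proof}

\section{Maps preserving circles}
\label{S:circles}

All fields in this section have characteristic zero.

\subsection{Harmonic quadruples}
An ordered quadruple $(a,b;c,d)$ is \emph{harmonic} if it is projectively equivalent to $(\infty,0;1,-1)$. In particular, its points are distinct. The following is a version of von Staudt's theorem for maps that need not be injective.

\begin{prop}\label{P:place}
Let $F,K$ be fields, and let $x\co\PP^1(F)\ra\PP^1(K)$ fix $\infty,0,1$. Suppose that every harmonic quadruple with at least three distinct images has harmonic image. Then $x$ is a place of $F$.
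\end{prop}
\begin{proof}
Let $O=x^{-1}(K)$. If $a,b\in O$ and $x(a)\neq x(b)$, the hypothesis gives
\[
x\bigl(\tfrac{a+b}{2}\bigr)=\tfrac{x(a)+x(b)}{2},\qquad x(2a-b)=2x(a)-x(b).
\]
So $x$ is the identity on $\frac12\ZZ$. Now let $a,b\in O$ be arbitrary, and let $c$ be a large integer. Taking the midpoint of $(a+c)/2$ and $(b-c)/2$ gives $x((a+b)/4)=(x(a)+x(b))/4$. Reflecting $2a-c$ in $-c/2$ gives $x(-2a)=-2x(a)$. Thus $O$ is a $\ZZ[1/2]$-module and $x|_O$ is additive.

The quadruple $(1,-1;a,1/a)$ is harmonic, so $x(1/a)=1/x(a)$ whenever $x(a)\neq\pm1$. For $a\in O$ and $c$ large, the identity
\[
\frac{1}{a-c}-\frac1{a+c}=\frac{2c}{a^2-c^2}
\]
then gives $x(a^2)=x(a)^2$. By polarization, $O$ is a ring and $x|_O$ is a homomorphism. Finally, $x(1/a)=0$ if $a\notin O$.
\end{proof}

\subsection{Propagation}
Let $F\supset\Qb$ and $K\supset K_0$ be field extensions, with $K_0$ algebraically closed. A \emph{circle} in $\PP^1(F)$ is a translate of $\PP^1(\Qb)$ by $\PGL_2(F)$. A circle in $\PP^1(K)$ is a translate of $\PP^1(K_0)$ by $\PGL_2(K)$. These are the chains of \cite{Be}. Three distinct points lie on a unique circle, and the circles through $\infty$ are the affine lines. A map $x\co\PP^1(F)\ra\PP^1(K)$ is \emph{circular} if it sends every circle into a circle. Equivalently, every quadruple with cross-ratio in $\Qb$ either has at most three images, or has an image with cross-ratio in $K_0$.

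For a non-zero constant matrix $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, possibly singular, and a non-constant $u$, we write $Mu=[au+b:cu+d]$.

\begin{lemma}\label{L:box}
Let $x$ be circular, $u\in F\setminus\Qb$ and $v\in K\setminus K_0$. Call a non-zero rational matrix $M$ \emph{good} if $x(Mu)=Mv$. All non-zero rational matrices are good in each of the following cases.
\begin{enumerate}
\item All non-zero integer matrices with entries in $[-27,27]$ are good.
\item $x$ is the identity on $\PP^1(\QQ)$, and $x(\lambda u)=\lambda v$ for all $\lambda\in\QQ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be an invertible rational matrix not proportional to $M$. The eigenlines of $E^{-1}M$ are algebraic, so $Mu\neq Eu$ and $Mv\neq Ev$. The pencil spanned by $M$ and $E$ therefore parameterizes bijectively a circle through $Mu$, and also a circle $\Gamma_E$ through $Mv$. If the pencil has three good members, no two proportional, then $x(Mu)\in\Gamma_E$.

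Call invertible matrices $E,E'$ \emph{transverse} in either of two cases: $M$ is invertible and $ME^{-1}$, $ME'^{-1}$ have no common eigenline; or $M$ is singular and $E(\ker M)\neq E'(\ker M)$. Then $M,E,E'$ are linearly independent. We claim that $\Gamma_E\cap\Gamma_{E'}=\{Mv\}$. Indeed, $Av=A'v$ only if $A,A'$ are proportional, or are singular with the same image. The image of a singular member of the first pencil is an eigenline of $ME^{-1}$. If $M$ is singular, these eigenlines are $Mv$ and $E(\ker M)$. The claim follows. So $M$ is good if each of two transverse pencils has three good members.

Transversality is implied by the non-vanishing of a non-zero polynomial of degree at most $8$ in the entries of $E,E'$. Take $\det E\det E'$ times $\det[M\adj E,M\adj E']$ in the first case, and times $\det(Ez,E'z)$, where $z$ spans $\ker M$, in the second.

(1) Suppose that all non-zero integer matrices with entries in $[-N,N]$ are good, where $N\geq27$. Let $M$ have entries in $[-N-1,N+1]$. Let the $(i,j)$ entries of $E,E'$ range over $\{-1,\dots,-9\}$ if $M_{ij}\geq0$, and over $\{1,\dots,9\}$ otherwise. This grid contains a transverse pair. The matrices $M+lE$ and $M+lE'$ are good for $l=1,2,3$. Hence $M$ is good.

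(2) All singular matrices are good. Suppose that $M$ is invertible with $bc\neq0$, and consider the good matrices $E=\mathrm{diag}(\lambda,1)$. The singular members $M-\mu E$ are given by $(a-\mu\lambda)(d-\mu)=bc$. Solving for $\lambda$ shows that this quadratic equation in $\mu$ has rational roots for infinitely many $\lambda\in\QQ^*$. Its discriminant $(a-d\lambda)^2+4bc\lambda$ vanishes for only finitely many $\lambda$. So infinitely many of these pencils have three good members. Any two of them are transverse, because a common eigenline would be a coordinate axis preserved by $M$. Hence $M$ is good.

For arbitrary $M$, take a transverse pair with non-zero off-diagonal entries. Almost all rational members of both pencils are then good.
\end{proof}

\begin{lemma}\label{L:field}
Suppose that $F$ is algebraic over $\QQ(t)$. Let $x$ be circular and equal to the identity on $\PP^1(\QQ)$. Put
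\[
U=\{f\in F^*: x(f)\in K^* \text{ and } x(\lambda f)=\lambda x(f) \text{ for all }\lambda\in\QQ\}.
\]
If $t\in U$ and $x(t)\notin K_0$, then $U\cup\{0\}$ is a field, and $x$ is a field embedding on it.
\end{lemma}
\begin{proof}
Let $G\subset F\times K$ be the graph of $x|_U$, and let $R$ be its $\QQ$-span. By the \emph{value} of an element of $R$ we mean its second coordinate. Let $e,e'\in G$ have values that are linearly independent over $K_0$, and write $e=(f,x(f))$. Lemma \ref{L:box}(2), applied to $z\mapsto x(fz)/x(f)$, gives
\begin{equation}\label{E:closure}
e\cdot M(e'/e)\in G\qquad\text{for all } M\in\GL_2(\QQ).
\end{equation}
In particular, $e+e'\in G$. Suppose instead that the values of $e,e'\in G$ are proportional and have non-zero sum. One of $1$ and $\theta=(t,x(t))$ has value independent of them; call it $w$. Then $e+w$, $e+w+e'$ and $e+e'$ lie in $G$, in turn.

It follows that every element of $R$ with non-zero value lies in $G$. Indeed, write it as a sum of elements of $G$, begin the sum with a large integer so that no partial sum has value zero, and subtract that integer at the end.

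If $e\in R$ has value outside $K_0$, then $e^2$ and $e^{-1}$ lie in $G$ by \eqref{E:closure}. For any $e,e'\in R$ and $w=N\theta$ with $N\gg 0$, we get
\[
2ee'=(w+e+e')^2-(w+e)^2-(w+e')^2+w^2\in R.
\]
So $R$ is a ring, and it meets $0\times K$ only in $0$. It is thus the graph of a homomorphism $\QQ[U]\ra K$. This homomorphism is injective on $\QQ[t]$, and hence injective, because $\QQ[U]$ is a domain algebraic over $\QQ[t]$. Therefore $R=G\cup\{0\}$. For $e\in G$, one of $e$ and $e\theta$ has value outside $K_0$, so $e$ is invertible in $R$.
\end{proof}

\subsection{The parallelogram rule}
Circular maps can be very degenerate. For instance, any function of a valuation trivial on $\Qb$ takes at most three values on each circle. One further condition rules out all such maps. Call a triple \emph{separated} if its images are distinct, and a quadruple \emph{free} if its images do not lie on a circle.

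\begin{prop}\label{P:rigidity}
Let $F=\Qb(t)$. Let $x$ be a circular map that fixes $\infty,0,1$ and has $x(t)\notin K_0$. Suppose that for all $\gamma\in\PGL_2(F)$ and $u\in F\setminus\Qb$,
\begin{equation}\label{E:parallelogram}
\gamma\{\infty,0,1,u\}\text{ is free}\quad\Longrightarrow\quad\gamma\{\infty,0,1,1-u\}\text{ is free}.
\end{equation}
Then $x(Mt)=Mx(t)$ for all non-zero rational matrices $M$.
\end{prop}
\begin{proof}
We show that $x$ is the identity on $\QQ$. Of the assumption on $x(t)$, we use only that the image of $x$ lies on no circle. So each step below also applies after changing coordinates, in the source and the target, to move any separated triple and its image to $(\infty,0,1)$. In particular, the conclusion applies to $z\mapsto x(tz)/x(t)$, and Lemma \ref{L:box}(2) finishes the proof.

Write $a\sim b$ if $a,b\in\PP^1(\Qb)$ and $x(a)=x(b)$.

\emph{Step 1: if $(\infty,p,q)$ is separated, with $p,q\in\Qb$, then translation by $q-p$ preserves $\sim$.}
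By \eqref{E:parallelogram}, if $\{\infty,a,b,c\}$ is free, then so is $\{\infty,a,b,a+b-c\}$. Suppose that $\{\infty,a,a+e,r\}$ is free. Then $\{\infty,a+e,r,r+e\}$ is free, and hence so is $\{\infty,a+e,r+e,a+2e\}$. The images of $(\infty,a+e,a+2e)$ and of $(\infty,a,a+e)$ determine the same circle. We have shown:
\begin{equation}\label{E:slide}
\{\infty,a,a+e,r\}\text{ free}\ \Longrightarrow\ \{\infty,r,r+e,a+e\}\text{ and }\{\infty,a,a+e,r+e\}\text{ free}.
\end{equation}

Put $e=q-p$, and let $(\infty,b,c)$ be another separated triple in $\PP^1(\Qb)$. Choose $r$ with $x(r)$ off the circle containing $x(\PP^1(\Qb))$. By \eqref{E:slide}, the quadruples $\{\infty,r,r+e,q\}$ and $\{\infty,r,r+c-b,c\}$ are free. Let $\Gamma$ be the circle containing the image of the line $r+\Qb$ and of $\infty$. Then $x(c)\notin\Gamma$, so $\{\infty,r,r+e,c\}$ is free. By \eqref{E:slide}, $x(c+e)\notin\Gamma$. Thus $\{\infty,r+c-b,r,c+e\}$ is free, and \eqref{E:slide} shows that $(\infty,b+e,c+e)$ is separated. The same holds with $-e$ in place of $e$. The separated triples containing $\infty$ determine $\sim$, so the claim follows.

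\emph{Step 2: the relation $\sim$ is reduction modulo a valuation of $\Qb$.}
Put
\[
\fo=\{a\in\Qb: a\not\sim\infty\},\qquad \fm=\{a\in\Qb:a\sim0\},\qquad V=\fo\setminus\fm .
\]
Let $e\in V$. By Step 1 in the coordinates $z$ and $1/z$, the relation $\sim$ is invariant under $\alpha(z)=z+e$ and $\beta(z)=z/(1-z/e)$. So it is invariant under $\alpha\beta\alpha(z)=-e^2/z$, and hence under $-1/z$ and $e^2z$. If $a\in\fm$, then $a+1\in V$. It follows that $\fo$ is the additive group generated by $V$, that $\fm$ is a subgroup, and that the classes of $\sim$ in $\fo$ are the cosets of $\fm$. Moreover, $a\notin\fo$ if and only if $1/a\in\fm$.

For $a\in\fm$ and $e\in V$ we have $e-a\in V$, and so
\[
a^2e=e^2\bigl((e-a)^2e^{-1}-e+2a\bigr)\in\fo .
\]
Thus the ring $\fo_1=\{a: a\fo\subset\fo\}\subset\fo$ contains the square of every element of $\fo$. Every element of $\Qb^*$ is a square $s^2$, and one of $s,1/s$ lies in $\fo$. So $\fo_1$ is a valuation ring. If $s^2\in\fo\setminus\fo_1$, then $s\notin\fo$, so $1/s\in\fo_1$ and $s=s^2/s\in\fo$, which is absurd. Hence $\fo=\fo_1$, and its maximal ideal is $\fm$.

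Let $\ell$ be the residue characteristic. A root of unity $\zeta$ has $x(\zeta)\neq0,\infty$. Also $x(\zeta)\neq1$ if the order of $\zeta$ has a prime factor other than $\ell$.

\emph{Step 3: $x$ is multiplicative on roots of unity.}
Let $\zeta,\xi$ be roots of unity, and let $r$ be a root of unity of large prime order. Choose $d$ with $\{r,0,\infty,d\}$ free. Sending $r$ and $x(r)$ to infinity, we obtain a triangle with vertices $0,\infty,d$ and a non-degenerate image triangle. On each side, in cyclic order, use the coordinate that equals $0$ and $\infty$ at the two vertices and $1$ at the point at infinity. Then $x$ induces three maps $\sigma_1,\sigma_2,\sigma_3\co\PP^1(\Qb)\ra\PP^1(K_0)$, with $\sigma_1(z)=x(rz)/x(r)$. Step 2 applies to each of them. Menelaus' theorem, used in both triangles, gives
\[
z_1z_2z_3=1\quad\Longrightarrow\quad\sigma_1(z_1)\sigma_2(z_2)\sigma_3(z_3)=1,
\]
provided no $\sigma_i(z_i)$ lies in $\{0,1,\infty\}$. Let $\mu$ be a root of unity of much larger prime order. For $\nu\in\{1,\zeta\}$, the proviso holds for both triples
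\[
\bigl(\nu\xi/r,\ \mu,\ r/(\nu\xi\mu)\bigr)\qquad\text{and}\qquad\bigl(\nu/r,\ \xi\mu,\ r/(\nu\xi\mu)\bigr).
\]
Hence $x(\nu\xi)/x(\nu)=\sigma_2(\xi\mu)/\sigma_2(\mu)$ for both values of $\nu$. So $x(\zeta\xi)=x(\zeta)x(\xi)$.

\emph{Step 4.}
Suppose that $\ell=2$, and let $\omega$ be a primitive cube root of unity. Then $x(\omega)$ is also one, and $1-\omega\sim\omega^2$. By Step 3 for the map $z\mapsto1-x(1-z)$, the number $1-x(\omega)^2$ is a cube root of unity. This is false in characteristic zero.

So $\ell\neq2$ and $x(-1)\neq 1$, and Step 3 gives $x(-1)=-1$. In other coordinates, this says that $x(2p-q)=2x(p)-x(q)$ for every separated triple $(\infty,p,q)$. Hence $x$ is the identity on $\ZZ$, and $\ell=0$. Then $(\infty,0,1/j)$ is separated for every $j\geq1$, so $x(i/j)=i\,x(1/j)$ for all $i\in\ZZ$. Taking $i=j$ gives $x(1/j)=1/j$.
\end{proof}

\section{Main positivity result}
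\label{S:main}

In this section $k=\Qb$, unless stated otherwise. Our sets of labels will be finite subsets $S\subset\PP^1(\Omega)$. Such a set carries the tautological configuration $\id$. A configuration on $S$ is \emph{admissible} if it fixes every quadruple that $\id$ fixes. An automorphism of $\Omega$ over $k$ multiplies all degrees $D(x)$ by the same positive number, and these automorphisms act transitively on $\Omega\setminus k$.

We first show that the parallelogram rule can be enforced at an arbitrarily small cost. This is the only use of Theorem \ref{T:alexeev}.

\begin{lemma}\label{L:parallelogram}
There is a constant $C_1$ with the following property. For all $\gamma\in\PGL_2(\Omega)$, $u\in\Omega\setminus k$ and $\epsilon>0$, there are a finite set $S\supset\gamma\{\infty,0,1,u,1-u\}$ and an $\RR$-divisor $E_{\gamma,u}$ on $\Mg{0,S}$ such that $E_{\gamma,u}(\id)\leq\epsilon$ and, for every admissible $x$,
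\[
E_{\gamma,u}(x)\geq0,\qquad P_{\gamma\{\infty,0,1,u\}}(x)\leq C_1\bigl(P_{\gamma\{\infty,0,1,1-u\}}(x)+E_{\gamma,u}(x)\bigr).
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{L:seed}, with $\Q_0=\emptyset$, to an F-nef divisor $D$ that is not nef. We get $\Q$, $E$, $C$, and a configuration $\iota$ with $D(\iota)<0$ and $E(\iota)\leq\epsilon'H(\iota)$. Here $\epsilon'\leq1/(2C)$ is as small as we like.

A configuration with four distinct points gives a multiple of an F-curve. So $\iota$ has at least five distinct points. Take a moving quadruple and a fifth label with a different image. If two quadruples among five distinct points have constant cross-ratio, then all do. So we can name the five labels $a,b,c,d,p$ so that the four quadruples containing $p$ move. These four are not in $\Q$. After a change of coordinate and an automorphism of $\Omega$,
\[
\iota(a,b,c,d,p)=(\infty,0,1,s,u)
\]
for some $s$. Lemma \ref{L:seed}(2) gives $H(\iota)\leq2Ch(u)$, so $E(\iota)\leq2C\epsilon'h(u)$.

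For distinct $j,l\in\{0,1,s\}$, the involution $z\mapsto j+(l-j)(u-j)/(z-j)$ preserves the set $\{\infty,j,l,u\}$. Composing the two involutions with the same $j$, in a suitable order, gives the dilations
\[
\alpha_0(z)=sz,\qquad \alpha_1(z)=1+\frac{z-1}{1-s},\qquad \alpha_s(z)=s+\frac{s-1}{s}(z-s).
\]
One checks that $\alpha_1\alpha_s\alpha_0(z)=1-z$. Thus $z\mapsto 1-z$ is a product $\sigma_1\cdots\sigma_6$, where $\sigma_i$ preserves $\iota(T_i)$ for some $T_i\notin\Q$.

Put $\iota_i=\gamma\sigma_1\cdots\sigma_i\iota$ for $0\leq i\leq6$. Let $S$ be the union of their images, and put $E_{\gamma,u}=\sum_i(\iota_i)_\sharp E$. Then $E_{\gamma,u}(\id)=7E(\iota)\leq\epsilon$ for small $\epsilon'$. If $x$ is admissible, each $x\iota_i$ fixes $\Q$, so $E(x\iota_i)\geq0$. Since $\iota_{i-1}(T_i)=\iota_i(T_i)$, we have $P_{T_i}(x\iota_{i-1})\leq H(x\iota_i)$. Lemma \ref{L:seed}(2) now gives
\begin{align*}
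H(x\iota_{i-1})&\leq C\bigl(E(x\iota_{i-1})+H(x\iota_i)\bigr)\qquad(1\leq i\leq 6),\\
H(x\iota_6)&\leq C\bigl(E(x\iota_6)+P_{\gamma\{\infty,0,1,1-u\}}(x)\bigr).
\end{align*}
As $P_{\gamma\{\infty,0,1,u\}}(x)\leq H(x\iota_0)$, we can take $C_1=C^7$.
\end{proof}

Let $\C\subset\PP^1(\QQ(t))$ be the set of points $Mt$, where $M$ runs over the non-zero integer matrices with entries in $[-27,27]$. It contains $-1$ and $T_0=\{\infty,0,1,t\}$. A configuration $x$ on a set containing $\C$ is \emph{standard} if, in a suitable coordinate, $x(Mt)=Mv$ for all these $M$ and some non-constant $v$.

\begin{prop}\label{P:witness}
There are a finite set $S\supset\C$ and a $\QQ$-divisor $D$ on $\Mg{0,S}$ such that $D(\id)<0$, and every admissible $x$ with $D(x)<0$ is standard.
\end{prop}
\begin{proof}
We claim that there are $\delta>0$ and a finite set $S_1$, with $\C\subset S_1\subset\PP^1(k(t))$, with the following property. An admissible $x$ on $S_1$ is standard if $P_{T_0}(x)>0$ and
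\begin{equation}\label{E:approximate}
P_{\gamma\{\infty,0,1,u\}}(x)\leq C_1P_{\gamma\{\infty,0,1,1-u\}}(x)+\delta P_{T_0}(x)
\end{equation}
for the finitely many $(\gamma,u)$ such that $u$ is non-constant and both quadruples lie in $S_1$.

Suppose not. Exhaust the countable set $\PP^1(k(t))$ by finite sets, and let $x_j$ be a counterexample on the $j$-th set with $\delta=1/j$. We may assume that $x_j$ sends $\infty,0,1$ to $\infty,0,1$. Let $K$ be the ultrapower of $\Omega$ for a non-principal ultrafilter, and put
\[
K_0=\bigl\{(z_j)\in K:\ \lim h(z_j)/P_{T_0}(x_j)=0\bigr\},
\]
the limit being taken along the ultrafilter. By the properties of $h$, this is an algebraically closed subfield. The $x_j$ define a circular map $x\co\PP^1(k(t))\ra\PP^1(K)$. A quadruple $T$ is free exactly when $\lim P_T(x_j)/P_{T_0}(x_j)\neq0$. So $x(t)\notin K_0$, and \eqref{E:approximate} implies \eqref{E:parallelogram}. By Proposition \ref{P:rigidity}, $x(Mt)=Mx(t)$ for all $M$. Since $\C$ is finite, some $x_j$ is standard. This contradiction proves the claim.

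Let $S$ be the union of $S_1$ and the sets given by Lemma \ref{L:parallelogram} for these $(\gamma,u)$. Put
\[
D=C_1\sum_{(\gamma,u)} E_{\gamma,u}-\delta P_{T_0}.
\]
Neither $\delta$ nor $S_1$ depends on $\epsilon$, so $D(\id)<0$ for small $\epsilon$. An admissible $x$ with $D(x)<0$ has $P_{T_0}(x)>0$ and satisfies \eqref{E:approximate}, so it is standard. Adding a small ample $\RR$-divisor makes $D$ rational and keeps both properties.
\end{proof}

So far we know only that some configuration is negative and that all negative ones are standard. A second round of gluing leaves a single negative curve up to conjugation. This gives a rational nef divisor with an exact zero.

\begin{theorem}\label{T:gadget}
There are a finite set $\Sigma\subset\PP^1(\Omega)$ containing $\infty,0,1,-1,t$, and a $\QQ$-divisor $G$ on $\Mg{0,\Sigma}$ with $G(\id)=0$, such that the following hold in almost all characteristics.
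\begin{enumerate}
\item $G$ is nef.
\item $G(x)\geq P_{T_0}(x)$ for every configuration $x$ such that $(x(\infty),x(0);x(1),x(-1))$ is not harmonic.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: gluing.}
Take $S$ and $D$ from Proposition \ref{P:witness}. Apply Lemma \ref{L:seed} with $\Q_0$ the set of quadruples fixed by $\id$, obtaining $\Q$, $\tau$, $C$, $E$. Put $\delta=\min(1,\tau)/(2C)$, and choose $\iota$ as in Lemma \ref{L:seed}(3) with $\epsilon<\delta/(|S|+1)$. It is admissible and $D(\iota)<0$, so it is standard. We may therefore assume that $\iota$ is the identity on $\C$.

For each label $s\in S$ with $y_s=\iota(s)\neq0,\infty$, choose $y_s'\in\{1,t\}$ such that $y_s/y_s'$ is not constant. Then $\iota$ moves $T_s=\{\infty,0,y_s',s\}$, so $T_s\notin\Q$. Let $\iota_s$ be $\iota$ followed by the involution $z\mapsto y_sy_s'/z$, so that $\iota_s(T_s)=\iota(T_s)$. Let $S'$ be the union of the images of $\iota$ and all $\iota_s$, and put
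\[
E'=\iota_\sharp(E-\delta H)+\sum_s(\iota_s)_\sharp E .
\]
By the choice of $\epsilon$, we have $E'(\id)<0$.

Let $x$ be admissible on $S'$ with $E'(x)<0$. The numbers $E(x\iota)$ and $E(x\iota_s)$ are non-negative, so each is less than $\delta H(x\iota)$. In particular, $D(x\iota)<0$. By Lemma \ref{L:seed}(2),
\[
H(x\iota_s)\geq P_{T_s}(x\iota_s)=P_{T_s}(x\iota)\geq H(x\iota)/(2C).
\]
So $E(x\iota_s)<\tau H(x\iota_s)$, that is, $D(x\iota_s)<0$. We conclude that $x\iota$ and all $x\iota_s$ are standard. After adding a small ample $\RR$-divisor, we may assume that $E'$ is rational; this conclusion and $E'(\id)<0$ still hold.

\emph{Step 2: rigidity.}
Let $F'$ be the field generated over $\QQ$ by the $y_s$. It is finite over $\QQ(t)$, and $S'\subset\PP^1(F')$. We claim that there is a finite set $\Sigma\supset S'$ such that every admissible $x$ on $\Sigma$ with $E'(x)<0$ agrees on $S'$, in a suitable coordinate, with a field embedding $F'\ra\Omega$.

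Otherwise, take counterexamples $x_j$ on finite sets exhausting $\PP^1(\Omega)$, normalized at $\infty,0,1$. They define a circular map $x\co\PP^1(\Omega)\ra\PP^1(K)$, where now $K$ and $K_0$ are the ultrapowers of $\Omega$ and $k$. By Step 1, Lemma \ref{L:box}(1) applies, with $u=t$, to $x$ and to each map
\[
z\longmapsto x(y_sy_s')\big/x(y_sy_s'/z).
\]
So $x$ is the identity on $\PP^1(\QQ)$, $x(t)\notin K_0$, and the set $U$ of Lemma \ref{L:field} contains $t$ and all $y_sy_s'$. By that lemma, $x$ is a field embedding on $F'$. The ring $\QQ[S'\setminus\{\infty\}]$ is finitely presented, so some $x_j|_{S'}$ extends to a homomorphism from it to $\Omega$. This homomorphism is injective, because $x_j(t)$ is transcendental. This contradiction proves the claim.

\emph{Step 3: the divisor.}
Let $Z_0\subset\Mg{0,S'}$ be the closure over $\QQ$ of the point $\id$. It is a curve whose geometric components are conjugate, and so numerically equivalent. Let $\Mg{0,\Sigma}\ra Y$ be the product of the forgetful maps for all quadruples of $\Sigma$ fixed by $\id$, and let $P$ be the sum of the corresponding $P_T$. Let $W$ be the image of $\Mg{0,\Sigma}$ in $\Mg{0,S'}\times Y$, and let $Z\subset W$ be the preimage of $Z_0$.

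Consider a curve in a fiber of $W\ra Y$ on which $E'$ is negative, and lift it to $\xi\in\Mg{0,\Sigma}(\Omega)$. By \eqref{E:vertices}, all $x_v$ are admissible, and $E'(x_v)<0$ for some $v$. By Step 2, $x_v|_{S'}$ is injective and defines a point of $Z_0$. By injectivity, this point is the image of $\xi$ in $\Mg{0,S'}$. So the curve lies in $Z$.

Let $\mu>0$ be the rational number with $(E'+2\mu H_{S'})(\id)=0$. By Lemma \ref{L:twist}, there is an $N\geq 0$ such that, in almost all characteristics, $E'+\mu H_{S'}+NP$ is non-negative on all curves of $W$ not contained in $Z$. Put
\[
G=\mu^{-1}\bigl(E'+2\mu H_{S'}+NP\bigr).
\]
Then $G(\id)=0$. If the point of $W$ defined by a configuration $x$ is not in $Z$, then $G(x)\geq H_{S'}(x)\geq P_{T_0}(x)$. Suppose that it is in $Z$. In almost all characteristics, $E'+2\mu H_{S'}$ has degree $0$ on every component of $Z_0$. So $G(x)=\mu^{-1}NP(x)\geq0$. If moreover $P_{T_0}(x)>0$, then $x(\infty),x(0),x(1)$ are distinct. Since $Z_0$ maps to the harmonic point of $\Mg{0,\{\infty,0,1,-1\}}$, the quadruple in (2) is then harmonic.
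\end{proof}

\section{Nef divisors on $\Mg{0,n}$}
\label{S:genus-zero}

\begin{theorem}\label{T:genus-zero}
Let $X$ be a projective variety over a number field, and let $\Lambda\subset\Pic(X)_\QQ$ be a subspace containing no non-zero numerically trivial class. Then there is a faithful map $\Lambda\ra\Pic(\Mg{0,m})_\QQ$ for some $m\geq 4$.
\end{theorem}
\begin{proof}
Write a basis of $\Lambda$ in terms of very ample bundles, and use these to embed $X$ in a product of projective spaces. Pull back along the finite maps $(\PP^1)^d\ra\PP^d$, and take a component that dominates $X$. Nefness is unaffected by finite surjective maps. So we may assume that $X\subset(\PP^1)^N$, and that each $L\in\Lambda$ is the restriction of $\O(b_1,\dots,b_N)$, where the $b_j=b_j(L)$ are linear in $L$.

Let $F$ be the function field of $X$, and let $y_1,\dots,y_N\in\PP^1(F)$ be the coordinates. After applying an element of $\PGL_2(\QQ)^N$, the set $B=\{\infty,0,1,y_1,\dots,y_N\}$ has $N+3$ elements. Put $T_j=\{\infty,0,1,y_j\}$.

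\emph{Step 1: finitely many harmonic conditions.}
There is a finite set $S_1$, with $B\subset S_1\subset\PP^1(F)$, with the following property. Let $K$ have characteristic zero or large, and let $x\co S_1\ra\PP^1(K)$ send $\infty,0,1$ to $\infty,0,1$. If every harmonic quadruple in $S_1$ with at least three distinct images has harmonic image, then $(x(y_1),\dots,x(y_N))\in X(K)$.

Indeed, otherwise take counterexamples on finite sets exhausting $\PP^1(F)$, the $j$-th one in characteristic $0$ or greater than $j$. Their ultraproduct takes values in a field of characteristic zero, and is a place by Proposition \ref{P:place}. A place specializes $(y_1,\dots,y_N)$ to a point of the closed subscheme $X$. This is a contradiction.

\emph{Step 2: the divisor $Q$.}
Consider all pairs consisting of an ordered harmonic quadruple $(a,b;c,d)$ in $S_1$ and a point $p\in B\setminus\{a,b,c\}$. We associate a divisor to each pair. If the cross-ratio of $(a,b,c,p)$ is algebraic over $\QQ$, take $P_{\{a,b,c,p\}}$. Otherwise, enlarge the set of labels by a new copy of $\Sigma$, with $(\infty,0,1,-1,t)$ identified with $(a,b,c,d,p)$, and take the corresponding copy of $G$. Let $S$ be the resulting set of labels, and let $Q$ be the sum of all these nef divisors on $\Mg{0,S}$. Put
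\[
\Psi(L)=\sum_j b_j(L)P_{T_j},\qquad \Vert L\Vert=\sum_j|b_j(L)| .
\]
It remains to check the two conditions of Lemma \ref{L:linear}.

\emph{Step 3: condition (1).}
Let $L$ be nef, let $s\geq\Vert L\Vert$, and let $x$ be a configuration on $S$. If $x(\infty),x(0),x(1)$ are not distinct, then $\Psi(L)(x)=0$. Otherwise, normalize them to be $\infty,0,1$. If the point $(x(y_j))_j$ lies on $X$, then $\Psi(L)(x)$ is the degree of $L$ at this point, which is non-negative.

If it does not, Step 1 gives a harmonic quadruple $(a,b;c,d)$ whose image is not harmonic and has at least three points. Reordering by a double transposition, we may assume that $x(a),x(b),x(c)$ are distinct. Let $z$ be the coordinate in which they are $\infty,0,1$. By Theorem \ref{T:gadget}(2),
\[
Q(x)\geq\sum_{p\in B\setminus\{a,b,c\}}P_{\{a,b,c,p\}}(x)=\sum_{p\in B}h\bigl(z(x(p))\bigr)\geq P_{T_j}(x)\qquad\text{for every }j .
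\]
In all cases $(\Psi(L)+sQ)(x)\geq0$.

\emph{Step 4: condition (2).}
We extend the inclusion $S_1\subset\PP^1(F)$ to a map $S\ra\PP^1(\overline F)$. For the copy of $\Sigma$ attached at $(a,b,c,d,p)$, let $\gamma\in\PGL_2(F)$ send $(\infty,0,1)$ to $(a,b,c)$. Embed $\overline{\QQ(t)}$ in $\overline F$ by sending $t$ to the transcendental element $\gamma^{-1}(p)$, and then apply $\gamma$. This sends $-1$ to $d$ and $t$ to $p$, as required.

Attaching tails if necessary, we get an $\overline F$-point of $\Mg{0,S}$. Let $V$ be its closure over $\QQ$. For each copy of $\Sigma$, the image of $V$ in $\Mg{0,\Sigma}$ is the closure of $\id$, on which $G$ has degree $0$. For each summand $P_{\{a,b,c,p\}}$ of $Q$, the image of $V$ in $\Mg{0,4}$ is finite. So $Q$ is numerically trivial on $V$. The forgetful maps for $T_1,\dots,T_N$ give a surjection $V\ra X$, and $\Psi(L)|_V$ is the pullback of $L$. These properties persist in almost all characteristics. So if $\Psi(L)+sQ$ is nef, then so is $L$.
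\end{proof}

\section{Nef divisors on $\Mg{g,n}$}
\label{S:positive-genus}

\subsection{Symmetric divisors}
The encoding of labels by primes in the next proof is due to Fedorchuk and Mellit \cite[Sections 3 and 4]{FM}, who used it to extend F-nef divisors. Here we must control all curves, and not only F-curves. A reduction morphism to a Hassett space removes the divisibility condition on the number of points.

\begin{prop}\label{P:symmetric}
For every $m\geq4$ and all large $g$, there is a faithful map
\[
\Pic(\Mg{0,m})_\QQ\ra\Pic(\Mg{0,g})_\QQ^{S_g}.
\]
\end{prop}
\begin{proof}
Write each divisor on $\Mg{0,m}$ as $D=D(f)$, with $f$ linear in $D$. Choose distinct primes $p_1,\dots,p_{m-1}$. Put $a_i=\prod_{j\neq i}p_j$ and $e=\sum a_i$, and let $g>4e$. For $w\in\ZZ$ put
\[
\supp w=\{i: p_i\nmid w\},\qquad \tilde f(w)=f(\supp w),\qquad q(w)=\#\{i<j: p_ip_j\nmid w\}.
\]
For $\varphi=\tilde f$ or $q$, let $D_g(\varphi)$ be the symmetric divisor on $\Mg{0,g}$ given by the function $I\mapsto\varphi(\min(|I|,g-|I|))$. Let $\rho\co\Mg{0,g}\ra\Mg{0,\A}$ be the reduction morphism for $\A=(1/e,\dots,1/e)$. Let $A$ be an ample divisor on $\Mg{0,\A}$, for instance the divisor $A(1/e,\dots,1/e)$ of \cite{Fed}. We check the conditions of Lemma \ref{L:linear} for
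\[
\Psi(D)=D_g(\tilde f),\qquad Q=N'\bigl(D_g(q)+N\rho^*A\bigr),\qquad N'\gg N\gg0.
\]

Let $x$ be a configuration on $g$ labels with $r\geq4$ distinct points, of multiplicities $w_1\leq\dots\leq w_r$. Let $y$ be the injective configuration of these $r$ points. There are finitely many tuples $w$, so we may treat each separately. We use that any fixed divisor is bounded in absolute value by a multiple of $H$, uniformly in almost all characteristics.

\emph{Case I: $w_1+\dots+w_{r-1}>e$.}
Here $\sum_l\min(1,w_l/e)>2$. So $\rho$ does not contract the component that carries $y$, and its $r$ special points remain distinct. Hence $\Mg{0,r}\ra\Mg{0,\A}$ contracts no curve meeting the interior. By Lemma \ref{L:twist}, $(\rho^*A)(x)$ is at least a fixed positive multiple of $H(y)$. It therefore dominates both $|D_g(q)(x)|$ and $|\Psi(D)(x)|/\Vert D\Vert$.

\emph{Case II: $w_1+\dots+w_{r-1}\leq e$.}
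Replace $w_r$ by $w_r-g$, so that $\sum w_l=0$. Then $D_g(\varphi)(x)$ is the value at $y$ of the divisor given by $I\mapsto\varphi(\sum_{l\in I}w_l)$. Put $R_i=\{l: p_i\nmid w_l\}$, and note that $|R_i|\neq1$. Both divisors are pulled back from the labels in $\bigcup R_i$. So we may assume that the $R_i$ cover $\{1,\dots,r\}$ and that still $r\geq4$.

The summand of $q$ indexed by $i<j$ gives zero if $|R_i\cup R_j|\leq3$. Otherwise it gives the pullback from $\Mg{0,R_i\cup R_j}$ of the ample divisor $\psi-\Delta$ plus an effective boundary divisor. Since $y$ is injective,
\begin{equation}\label{E:q}
D_g(q)(x)\geq\sum_{i<j}(\psi-\Delta)(y|_{R_i\cup R_j})\geq0 .
\end{equation}

Suppose first that all $|R_i\cup R_j|\leq3$. Since $r\geq4$, the non-empty $R_i$ are pairs with a common element $l_0$. Define $\iota\co\{1,\dots,m\}\ra\{1,\dots,r\}$ by $R_i=\{l_0,\iota(i)\}$ when $R_i\neq\emptyset$, and send all other labels to $l_0$. For $I\not\ni l_0$ we have $\supp(\sum_{l\in I}w_l)=\iota^{-1}(I)$. So $\Psi(D)(x)=D(y\iota)$, which is non-negative if $D$ is nef.

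Suppose now that some $|R_i\cup R_j|\geq4$. We claim that an injective $y$ has constant moduli if all $y|_{R_i\cup R_j}$ do. If some $R_i$ has at least three elements, this is clear in the coordinate that three of them define. Otherwise two of the pairs $R_i$ are disjoint, with images $\{0,\infty\}$ and $\{1,\lambda\}$ for a constant $\lambda$. A pair with exactly one point among these four is disjoint from one of the two pairs, so its other point is constant. A pair $\{u,v\}$ disjoint from both satisfies
\[
u=\mu v,\qquad (\mu v-1)(v-\lambda)=\nu(\mu v-\lambda)(v-1)
\]
for constants $\mu,\nu\neq0,1$. The coefficient of $v^2$ is $\mu(1-\nu)\neq0$, so $v$ and $u$ are constant. This proves the claim. By Lemma \ref{L:twist} and \eqref{E:q}, $D_g(q)(x)$ is at least a fixed positive multiple of $H(y)$, and so dominates $|\Psi(D)(x)|/\Vert D\Vert$.

This proves condition (1). For (2), use the attaching map $\Mg{0,m}\ra\Mg{0,g}$ with multiplicities $(a_1,\dots,a_{m-1},g-e)$. Its composition with $\rho$ is constant, and $R_i=\{i,m\}$ for every $i$. So it pulls $Q$ back to $0$ and $\Psi(D)$ back to $D$.
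\end{proof}

\subsection{Main result}
Let $\beta\co\Mg{0,g+n}\ra\Mg{g,n}$ attach a fixed nodal curve of genus one at each of the first $g$ points. The Bridge Theorem \cite[Theorem 0.3]{GKM} says that, in characteristic other than $2$, a divisor $D$ on $\Mg{g,n}$ is nef if and only if it is F-nef and $\beta^*D$ is nef. The next lemma is essentially the argument of \cite[Theorem 4.7]{GKM}.

\begin{lemma}\label{L:bridge}
For $g\geq1$ and $g+n\geq4$, there is a faithful map $\Pic(\Mg{0,g+n})_\QQ^{S_g}\ra\Pic(\Mg{g,n})_\QQ$.
\end{lemma}
\begin{proof}
An $S_g$-invariant function $f$ on subsets is a function of pairs $(i,I)$, with $0\leq i\leq g$ and $I\subset\{1,\dots,n\}$. Choosing $f$ linearly in $D=D(f)$, put $\Psi(D)=-\sum f(i,I)\delta_{i,I}$, where $\delta_{0,\{j\}}=-\psi_j$. Then $\beta^*\Psi(D)=D$. Put $q(i,I)=(i+|I|)(g+n-i-|I|)$ and
\[
Q=a\lambda-b\delta_{\mathrm{irr}}-\sum q(i,I)\delta_{i,I},\qquad a\gg b\gg0 .
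\]
Then $\beta^*Q=D(q)=0$ by Keel's relations.

There are six types of F-curves \cite[Theorem 2.1]{GKM}. Those of the last type are numerically proportional to curves in the image of $\beta$. On the other five types, the degree of $Q$ is a positive multiple of
\[
a-12b+q(1,\emptyset),\quad b,\quad q(i,I),\quad 2b-q(i,I),\quad q(i,I)+q(j,J)-q(i+j,I\sqcup J),
\]
respectively. Here $(i,I)$ and $(j,J)$ differ from $(0,\emptyset)$, and $i\leq g-2$ in the third expression. The last expression equals $2(i+|I|)(j+|J|)$. So all five are positive. By the Bridge Theorem, $\Psi$ and a large multiple of $Q$ satisfy the conditions of Lemma \ref{L:linear}.
\end{proof}

\begin{theorem}\label{T:main}
Let $X$ be a projective variety over a number field, and let $L_1,\dots,L_r$ be numerically independent line bundles on $X$. For all but finitely many pairs $(g,n)$, there are $\QQ$-divisors $D_1,\dots,D_r$ on $\Mg{g,n}$ such that, in almost all characteristics,
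\[
\Bigl\{a\in\RR^r: \sum a_iL_i\text{ is nef}\Bigr\}=\Bigl\{a\in\RR^r:\sum a_iD_i\text{ is nef}\Bigr\}.
\]
\end{theorem}
\begin{proof}
Compositions of faithful maps are faithful, and so is pullback by a forgetful morphism. Take $m$ from Theorem \ref{T:genus-zero}. If $g$ is large, Proposition \ref{P:symmetric} and Lemma \ref{L:bridge} give the result on $\Mg{g}$, and hence on every $\Mg{g,n}$. If $n\geq m$, pull back to $\Mg{0,g+n}$ by forgetting all but the last $m$ points, and apply Lemma \ref{L:bridge} if $g\geq1$. Only finitely many pairs remain.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{C:cones}
In characteristic zero, each of the following holds for all but finitely many $(g,n)$.
\begin{enumerate}
\item The nef cone of a given projective variety over $\Qb$ is linearly isomorphic to the intersection of the nef cone of $\Mg{g,n}$ with a rational subspace.
\item The same is true of the cone of positive semidefinite matrices of a given size, and of each of its rational linear sections.
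\item The nef cone of $\Mg{g,n}$ is not semialgebraic.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), choose a number field over which the variety and a basis of its N\'eron--Severi space are defined. Nefness is invariant under conjugation, so Theorem \ref{T:main} applies. The $D_i$ are linearly independent, because a nef cone contains no line. For (2), take a power of an elliptic curve without complex multiplication. For (3), take a rational elliptic surface with infinitely many sections. Its closed cone of curves has infinitely many isolated extremal rays, so neither that cone nor its dual is semialgebraic.
\end{proof}

\begin{corollary}\label{C:primes}
For all but finitely many $(g,n)$, there is a divisor on $\Mg{g,n}$ that is nef in characteristic zero and, for large primes $p$, is nef in characteristic $p$ if and only if $p\equiv\pm1\pmod 8$. The nef cones of $\Mg{g,n}$ over the fields $\overline{\mathbb F}_p$ form an infinite set.
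\end{corollary}
\begin{proof}
Let $B\subset\PP^2$ be the Fermat quartic and $\mathcal E=\Omega^1_{\PP^2}|_B$. Put $X=\PP(\mathcal E)$ and $L=-K_{X/B}$. In characteristic $p$, the class $L$ is nef exactly when all Frobenius pullbacks of $\mathcal E$ are semistable. This happens exactly when the cone over $B$ has Hilbert--Kunz multiplicity $3$ \cite{Br, Tr}. That multiplicity is $3$ for $p\equiv\pm1\pmod 8$, and $3+p^{-2}$ for $p\equiv\pm3\pmod 8$ \cite{HM}. By specialization, $L$ is also nef in characteristic zero. Theorem \ref{T:main} gives the required divisor $D$.

If there were only finitely many cones, one of them would occur for infinitely many $p\equiv3\pmod8$. A divisor that is ample in characteristic zero is ample for large $p$. So this closed cone would contain the nef cone of characteristic zero, and with it $D$. This is a contradiction.
\end{proof}

\subsection{Possible extensions}
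The proof uses compactness three times and gives no explicit bound on the exceptional pairs $(g,n)$ or primes. It concerns only numerical properties: we do not know whether the $D_i$ can be chosen so that semiample classes correspond as well. By Theorem \ref{T:main}, an algorithm deciding nefness on each $\Mg{g}$ would give one on each projective variety over $\Qb$. We do not know whether such algorithms exist.

\end{document}
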